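\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\Om}{\widehat{\Omega}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}

\title{Double ramification cycle relations for normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Clader and Janda proved that Pixton's formula for the double ramification cycle vanishes in codimension greater than $g$. We extend these relations from Abel--Jacobi sections to all admissible normal functions, with values in intermediate Jacobians of any weight, and we find the exact range in which they hold. An explicit class, built from the biextension divisor and the local monodromy, vanishes in the Chow ring in codimension $d$ if and only if $d$ exceeds the rank of the normal function. We show how the theorem of Clader and Janda follows from the case of Jacobians.
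\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k$ and integers $A=(a_1,\ldots,a_n)$ with sum $k(2g-2+n)$. The line bundle $\omega_{\log}^{\otimes k}(-\sum a_i[x_i])$ defines a section $\nu_{A,k}$ of the universal Jacobian over $\mathcal{M}_{g,n}$, and the double ramification cycle extends the class of its zero locus to $\M_{g,n}$. The theta class of a principally polarized abelian scheme satisfies
\[\Theta^g=g!\,[0],\qquad \Theta^{g+1}=0,\]
by \cite{DM}. Over curves of compact type, the first identity leads to Hain's formula for the double ramification cycle \cite{Hain}, and the second to the relations of Grushevsky and Zakharov \cite{GZ}.

When the Jacobian degenerates, both identities need boundary corrections. Pixton proposed a corrected version $\Omega_{g,A,k}\in A^*(\M_{g,n})$ of $\exp(\nu_{A,k}^*\Theta)$. Its codimension-$g$ part is the double ramification cycle \cite{JPPZ,BHPSS}, and its higher parts vanish:

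\begin{theorem}[{Clader--Janda \cite[Theorems 1.2 and 5.4]{CJ}}]\label{CJ}
One has $[\Omega_{g,A,k}]_d=0$ for all $d>g$.
\end{theorem}

This theorem has since been extended to stable maps \cite{Bae} and to arbitrary line bundles on nodal curves \cite[Theorem 8]{BHPSS}. Beyond Jacobians, Bae, Feusi, Iribar L\'opez and Molcho \cite[Theorem C]{BFIM} recently extended the relation $\Theta^{g+1}=0$ across degenerations of principally polarized abelian varieties of torus rank at most one.

Hain's work takes place in the much wider setting of normal functions, and it is there that we prove the relations. Let $S$ be a smooth projective complex variety, $D\subset S$ a simple normal crossings divisor, and $U=S\setminus D$. Let $\V$ be a polarized variation of integral Hodge structure of weight $-1$ on $U$. We assume that its local monodromy is unipotent, as can always be arranged by a finite cover. Let $\nu$ be an admissible normal function with values in $\V$. The basic examples are sections of abelian schemes and, more generally, the Abel--Jacobi images of families of homologically trivial cycles of any codimension.

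The role of $\nu^*\Theta$ is played by a class $\eta\in A^1(S)$, half the Lear extension of Hain's biextension bundle. The boundary correction depends only on the local monodromy. At a point where $D$ has $p$ branches, the logarithms of the monodromies of $\nu$ are the Hamiltonian vector fields of quadratic functions $q_1,\ldots,q_p$ on a symplectic affine space. The critical value of $\sum \ell_jq_j$ defines a concave function $\mu(\ell)$ on $\R^p_{\geq0}$, Hain's height jump. Form its Newton region and the Laplace transform of that region:
\begin{equation}\label{Imu}
\N(\mu)=\{x\in\R^p \mid x\cdot\ell\geq\mu(\ell)\text{ for all }\ell\geq0\},\qquad
I_\mu(\ell)=\ell_1\cdots\ell_p\int_{\N(\mu)}e^{-x\cdot\ell}\,dx.
\end{equation}
The $I_\mu$ constitute a piecewise power series, and so they define a sum $\Phi(I_\mu)$ of decorated boundary strata. We set
\begin{equation}\label{class}
\Om_\nu:=e^{\eta}\,\Phi(I_\mu)\in A^*(S).
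\end{equation}
Here and throughout, Chow groups have real coefficients.

The \emph{rank} $\rk\nu$ is the maximal complex rank of the derivative of $\nu$ in a flat trivialization of the family of intermediate Jacobians. Equivalently, it is the maximal rank of a canonical semipositive $(1,1)$-form $\omega$ on $U$, the \emph{Betti form}. It is at most the Hodge number $h^{-1,0}(\V)$. Our main result is the following:

\begin{theorem}\label{main}
For every admissible normal function $\nu$,
\[[\Om_\nu]_d=0\ \text{ in }A^d(S)\quad\Longleftrightarrow\quad d>\rk\nu.\]
In particular, $[\Om_\nu]_d=0$ for all $d>h^{-1,0}(\V)$.
\end{theorem}

For abelian schemes, this gives the relations in every torus rank and for every polarization. In higher weight, the intermediate Jacobians are not algebraic, and $h^{-1,0}$ is smaller than their dimension. In that case even the restriction of the relation to $U$, which says that a power of the biextension class is rationally equivalent to zero, appears to be new.

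The proof has three steps. First, we identify $d!\,[\Om_\nu]_d$ with the $d$th power of a limit of divisors on blow-ups of $S$, and we show that such powers satisfy the projection formula in the Chow ring. Second, for an abelian scheme of dimension $g$, we complete a square along the fibers to see that $r^{g-d}(r-1)^d[\Om_\nu]_d$ is a polynomial in $r$. This forces vanishing for $d>g$. Third, the Ax--Schanuel theorem splits any $\nu$ into a section of an abelian scheme of some dimension $g'$ and a normal function pulled back from a variety of dimension at most $\rk\nu-g'$.

The nonvanishing comes from a Chern--Weil formula, which needs no lattice.

\begin{theorem}\label{main2}
Let $\nu$ be an admissible normal function for a polarized variation of \emph{real} Hodge structure with unipotent local monodromy. Then $\Om_\nu$ is defined in $H^*(S,\R)$, and
\[\int_S[\Om_\nu]_d\cup[\xi]=\frac1{d!}\int_U\omega^d\wedge\xi\]
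for every closed form $\xi$ of bidegree $(\dim S-d,\dim S-d)$. Consequently, $[\Om_\nu]_d$ vanishes in cohomology if and only if $d>\rk\nu$.
\end{theorem}

For real factors of abelian schemes, we also obtain relations in the Chow ring; see Theorem~\ref{real}. For example, real multiplication by a field $F$ yields relations in every codimension above $g/[F:\Q]$. For general real variations, we prove only the cohomological statement.

Applied to $\nu_{A,k}$, formula \eqref{class} gives a class $\Om_{g,A,k}$ on $\M_{g,n}$. It is the part of Pixton's class of highest degree in $(A,k)$, and it determines the other parts. To state this, let $\iota_j:\M_{g-j,n+2j}\to\M_{g,n}$ glue the last $j$ pairs of markings, and let $Z$ be the linear functional sending $u_1^{i_1}\cdots u_j^{i_j}$ to $\zeta(-1-i_1)\cdots\zeta(-1-i_j)$.

\begin{theorem}\label{main3}
The class $[\Om_{g,A,k}]_d$ is a homogeneous polynomial of degree $2d$ in $(A,k)$, and
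\[\Omega_{g,A,k}=\sum_{j=0}^g\frac1{2^jj!}\,\iota_{j*}Z\Big(\Om_{g-j,(A,u_1,-u_1,\ldots,u_j,-u_j),k}\Big).\]
Hence Theorem~\ref{main} implies Theorem~\ref{CJ}.
\end{theorem}

\begin{remark}
Several ingredients are due to others. The formula for $\mu$, its positivity and concavity, and the plurisubharmonic extension of the biextension metric go back to Brosnan--Pearlstein \cite{BP} and Burgos Gil--Holmes--de Jong \cite{BHJ2}. We prove them again on the way to a uniform estimate in several variables, which for abelian schemes is known in sharper form \cite{BHJ1}. For abelian schemes, the limit divisor is the one studied in \cite{BBHJ1,BBHJ2,YZ}, and Chern--Weil formulas for its top power are proved in \cite{BBHJ1,GV}. Our cutoff argument follows Gauthier and Vigny \cite{GV}. Integrals over Newton regions were used by Aluffi \cite{Aluffi} to compute Segre classes. The use of Ax--Schanuel follows the formulas for the rank due to Gao \cite{Gao} and Gao--Zhang \cite{GaoZhang}. Finally, the reconstruction of Pixton's class from its highest-degree part is due to Bae, Molcho and Pixton \cite{BMP}, building on a formula of Zagier \cite{Pixton}. What we add in Theorem~\ref{main3} is the identification of that part with \eqref{class}.
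\end{remark}

\subsection{Outline of the paper}

Section~\ref{prelim} sets up the intersection theory of limit divisors and defines $\Om_\nu$. The definition relies on an estimate for the Betti form near the boundary, which we prove in Section~\ref{asymp}. Theorem~\ref{main2} is proved in Section~\ref{CW}. Section~\ref{chow} contains the proof of Theorem~\ref{main} and its variant for real multiplication. In Section~\ref{curves}, we return to curves and prove Theorem~\ref{main3}.

\section{Preliminaries on Newton regions and normal functions}\label{prelim}

\subsection{Conical divisors}\label{conical}

A \emph{pair} $(S,D)$ consists of a smooth, proper, irreducible Deligne--Mumford stack and a normal crossings divisor. Except in this subsection and in Section~\ref{curves}, $S$ is a projective variety of dimension $n$ and the components of $D$ are smooth. A \emph{morphism of pairs} is a morphism $f:S'\to S$ with $f^{-1}(D)\subset D'$. It is an \emph{alteration} if it is surjective and generically finite.

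The cone complex $\Sigma$ of a pair has a cone $\R^p_{\geq0}$ for each stratum along which $D$ has $p$ branches. We write $\ell_1,\ldots,\ell_p$ for the coordinates and $|\ell|=\sum|\ell_j|$. A morphism of pairs induces a map of cone complexes that is linear on each cone. A piecewise power series is a power series on each cone, compatible with restriction to faces. There is a ring homomorphism $\Phi$ from piecewise power series to $A^*(S)$; see \cite{MPS,HMPPS}. If $D$ has smooth components, a monomial $\prod\ell_j^{i_j}$ with all $i_j\geq1$, on the cone of a closed stratum $Y$, contributes $[Y]\prod D_j^{i_j-1}$.

We call a function $\mu$ on $\Sigma$ \emph{conical} if, on each cone, it is homogeneous of degree one, concave, and Lipschitz. Let $M$ be an integer with $|\mu(\ell)-\mu(\ell')|\leq M|\ell-\ell'|$. The supergradients of $\mu$ at interior points lie in $[-M,M]^p$, so
\[\N(\mu)=\big(\N(\mu)\cap[-M,M]^p\big)+\R^p_{\geq0}.\]
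In particular, replacing a coordinate $x_j>M$ by $M$ does not affect membership in $\N(\mu)$. If $\mu_J$ denotes the restriction of $\mu$ to the face $\R^J_{\geq0}$, then $\N(\mu_J)$ is the projection of $\N(\mu)$, and it is also the slice on which $x_j=M$ for $j\notin J$. Cutting up the integral \eqref{Imu}, we obtain
\begin{equation}\label{box}
I_\mu=\sum_{J\subset\{1,\ldots,p\}}\ \prod_{j\notin J}e^{-M\ell_j}\prod_{j\in J}\ell_j\int_{\N(\mu_J)\cap[-M,M]^J}e^{-x\cdot\ell}\,dx.
\end{equation}
Thus $I_\mu$ is entire and compatible with faces. Moreover, for fixed $M$, its Taylor coefficients are continuous in $\mu$ for uniform convergence on $|\ell|=1$. The functions
\[\mu^{(i)}(\ell):=\min\{x\cdot\ell\mid x\in\N(\mu)\cap\tfrac1i\Z^p\}\]
are compatible with faces, rational piecewise linear, and conical with the same bound $M$. They satisfy $\mu\leq\mu^{(i)}\leq\mu+|\ell|/i$.

\begin{lemma}[Brion, Aluffi]\label{brion}
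Let $\mu$ be conical, and let $b:\widetilde S\to S$ be the modification given by a smooth subdivision of $\Sigma$ on whose cones $\mu$ is linear. Then $b_*e^{-\Phi(\mu)}=\Phi(I_\mu)$.
\end{lemma}

\begin{proof}
Fix a cone $\R^p_{\geq0}$ of $\Sigma$. Let $\tau$ run over the $p$-dimensional cones subdividing it, with coordinates $\ell^\tau_1,\ldots,\ell^\tau_p$, and write $\mu|_\tau=x_\tau\cdot\ell$. Since $\Phi$ is flat pullback from the Artin fan, $b_*$ is computed by the toric formula of \cite{Brion96}. This gives
\[\ell_1\cdots\ell_p\sum_\tau\frac{e^{-x_\tau\cdot\ell}}{\ell^\tau_1\cdots\ell^\tau_p}.\]
The cones $\tau$ refine the normal fan of the polyhedron $\N(\mu)$, so the sum is the expansion of $\int_{\N(\mu)}e^{-x\cdot\ell}dx$ over vertices \cite{Brion88}.
\end{proof}

A \emph{conical divisor} is a pair $\D=(\eta,\mu)$ with $\eta\in A^1(S)$ and $\mu$ conical. We identify $(\eta,\mu)$ with $(\eta+\Phi(\lambda),\mu+\lambda)$ whenever $\lambda$ is linear on each cone, so $\D$ should be thought of as $\eta-\mu$. Conical divisors can be added, and pulled back along morphisms of pairs. Because $I_{\mu+\lambda}=e^{-\lambda}I_\mu$, the class
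\[\langle\D^d\rangle:=d!\,[e^\eta\Phi(I_\mu)]_d\]
is well defined. We define $\langle\D_1\cdots\D_d\rangle\in A^d(S)$ from it by the polarization formula.

\begin{lemma}\label{product}
This product is symmetric and additive in each argument. Let $f:S'\to S$ be a morphism of pairs and let $\Pi=\D_1\cdots\D_d$ be a product of conical divisors on $S$.
\begin{enumerate}
\item If $f$ is an alteration, then $f_*\langle f^*\Pi\rangle=\deg(f)\langle\Pi\rangle$.
\item Suppose that $f$ is surjective of relative dimension $g$ and that $f(D')\neq S$. If $\D'=(\eta',\mu')$, then $f_*\langle(\D')^gf^*\Pi\rangle=\delta\,\langle\Pi\rangle$, where $\delta$ is the degree of $(\eta')^g$ on a general fiber.
\item If $d>\dim S$, then $\langle\Pi'\,f^*\Pi\rangle=0$ for every product $\Pi'$ of conical divisors on $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the functions involved are rational piecewise linear, Lemma~\ref{brion} gives
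\[\langle\D_1\cdots\D_d\rangle=b_*\prod_j\big(b^*\eta_j-\Phi(\mu_j)\big)\]
for any sufficiently fine subdivision. We can choose the subdivisions so that $f$ lifts to $\widetilde S'\to\widetilde S$, and all of the assertions are then standard facts about Cartier divisors. In general, replace each $\mu$ by $\mu^{(i)}$. Sums and pullbacks of these approximations converge uniformly, with bounded Lipschitz constants. By \eqref{box}, the resulting classes converge inside a fixed finite-dimensional subspace of the Chow group, so the identities pass to the limit.
\end{proof}

Everything above holds in cohomology as well, with $\eta\in H^{1,1}(S,\R)$.

\subsection{Normal functions}

Let $(\V,Q)$ be a polarized variation of real Hodge structure of weight $-1$ on $U$, with unipotent local monodromy. The Hodge norm of a real vector is given by $\|v\|^2=Q(Cv,v)$, where $C$ is the Weil operator. A \emph{normal function} $\nu$ is an extension of variations of mixed Hodge structure
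\[0\to\V\to\E\to\R(0)\to0.\]
An \emph{arc} is a holomorphic map $\gamma$ from a disc to $S$ that sends the punctured disc into $U$. Its \emph{contact vector} $m\in\Z^p_{\geq0}$ records its orders of contact with the branches of $D$. The normal function is \emph{admissible} if, along every arc, the Hodge filtration extends to Deligne's extension of $\E$, compatibly with the limit filtrations on $\V$ and $\R(0)$, and the relative weight filtration exists \cite{Kashiwara,Saito}.

Let $\W\subset\E_\R$ be the preimage of $1$, a local system of affine spaces. Since $\V_\R\to\V_\C/F^0$ is bijective, $\W$ has a unique smooth section $\sigma$ that lies in $F^0$. Griffiths transversality gives $\nabla^{1,0}\sigma\in F^{-1}$, and holomorphy of $F^0$ gives $\nabla^{0,1}\sigma\in F^0$. As $\sigma$ is real, it follows that
\begin{equation}\label{type}
\nabla^{1,0}\sigma\ \text{ takes values in }\ F^{-1}\cap\overline{F^0}=\V^{-1,0}.
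\end{equation}
The Betti form $\omega:=\frac12Q(\nabla\sigma,\nabla\sigma)$ is therefore a closed $(1,1)$-form, with $\omega(v,Jv)=\|\nabla_v\sigma\|^2$ for real tangent vectors $v$. Its maximal rank is $\rk\nu$, and \eqref{type} shows that $\rk\nu\leq h^{-1,0}$.

Consider a polydisc in which $D=\{t_1\cdots t_p=0\}$, and write $t_j=e^{2\pi iz_j}$. On the universal cover of the complement of $D$, we view $\sigma$ as a function with values in a fixed affine space $W$ under a vector space $V$. It transforms by $e^{N_j}$ under $z_j\mapsto z_j+1$. For $m\in\Z^p_{\geq0}$, put $N_m=\sum m_jN_j$. The existence of the relative weight filtration provides $w\in W$ for which $N_mw$ has weight at most $-2$ in the monodromy filtration of $V$ centered at $-1$. Such a vector lies in $N_mV$. Hence there is a point
\[w_m\in W\quad\text{with}\quad N_mw_m=0.\]
Writing $w_j$ for such a point when $N_m=N_j$, set
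\[q_j(w):=\tfrac12Q(w-w_j,N_jw).\]
This is independent of the choice of $w_j$, and $dq_j=Q(dw,N_jw)$. The critical points of $\sum m_jq_j$ are thus the points $w_m$. They form an affine subspace, so the critical value
\[\mu(m):=\sum_jm_jq_j(w_m)\]
is well defined. It is a function on the integral points of $\Sigma$, and it vanishes on the rays.

We normalize $d^c$ so that $dd^c\log|t|^2=\delta_0$. The following is proved in Section~\ref{asymp}.

\begin{proposition}\label{estimate}
Let $\nu$ be admissible.
\begin{enumerate}
\item The extension of $\omega$ by zero is a closed positive current $\overline\omega$ on $S$.
\item If $\phi$ is a local potential of $\overline\omega$ and $\gamma$ is an arc with contact vector $m$, then $dd^c(\phi\circ\gamma)$ has mass $\mu(m)$ at the origin.
\item The function $\mu$ extends to a conical function on $\Sigma$.
\item Put $\ell_j=-\log|t_j|^2$. Each point of $S$ has a neighborhood on which, for every $\epsilon>0$,
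\[|\phi+\mu(\ell)|\leq\epsilon|\ell|+O_\epsilon(1).\]
\end{enumerate}
\end{proposition}

\subsection{The class of a normal function}

For real $\nu$, we let $\eta\in H^{1,1}(S,\R)$ be the class of $\overline\omega$.

Suppose now that $\nu$ is integral. It is then a section of the family of intermediate Jacobians. Pulling back the Poincar\'e bundle by $\nu$ and the polarization gives Hain's biextension bundle $B$, a Hermitian holomorphic line bundle on $U$ with Chern form $2\omega$; see \cite{Hain}. In a polydisc, the metric $\|\cdot\|^2e^{2\phi}$ is flat. So $B$ has a holomorphic frame off $D$ whose squared norm is $e^{-2\phi}\prod|t_j|^{2c_j}$, with $0\leq c_j<1$. Any two such frames have the same exponents $c_j$ and differ by a unit on the polydisc. They therefore define an extension $\overline B$ to $S$, which is algebraic by GAGA. We set
\[\eta:=\tfrac12\Big(c_1(\overline B)+\sum c_jD_j\Big)\in A^1(S).\]
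This is half the Lear extension, and its cohomology class is that of $\overline\omega$.

In both cases we put $\D_\nu:=(\eta,\mu)$, so that $[\Om_\nu]_d=\langle\D_\nu^d\rangle/d!$.

\begin{lemma}\label{functorial}
If $f:S'\to S$ is a morphism of pairs, then $\D_{f^*\nu}=f^*\D_\nu$.
\end{lemma}

\begin{proof}
The function $\phi\circ f$ is plurisubharmonic, and $dd^c(\phi\circ f)=f^*\omega$ off $D'$. By the support theorem and Proposition~\ref{estimate}(2), $\phi\circ f=\phi'+\sum\lambda_j\log|t_j'|^2$, where $\phi'$ is a potential for $f^*\nu$ and $\lambda_j$ is the value of $f^*\mu$ on the ray of $D'_j$. Comparing currents, or frames in the integral case, gives $\eta'=f^*\eta-\sum\lambda_jD'_j$. Restricting to arcs gives $\mu'=f^*\mu-\sum\lambda_j\ell'_j$.
\end{proof}

By Proposition~\ref{estimate}(2), $\D_\nu$ depends only on the Hermitian line bundle $B$, and it is additive under tensor products. It thus inherits the formal properties of the Poincar\'e bundle: it is quadratic in $\nu$, additive in $Q$, additive under orthogonal sums, and compatible with isogenies. In particular, it is defined for $\nu$ and $Q$ with rational coefficients.

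\begin{remark}
When $p=2$ and $(q_1,q_2)=(\frac12y^2,\frac12(1-y)^2)$ for an affine function $y$, the Newton region is $\sqrt{2x_1}+\sqrt{2x_2}\geq1$, and
\[I_\mu=1-\sum_{i,j\geq1}\frac{(2i)!\,(2j)!}{(2i+2j)!}\,\frac{(-\ell_1/2)^i}{i!}\,\frac{(-\ell_2/2)^j}{j!}.\]
This is the series in \cite[Theorem C]{BFIM}. On $\M_{1,2}$ with $A=(1,-1)$, for example, the relation in codimension two reads $\frac18\int(\psi_1+\psi_2)^2=\frac12\cdot\frac1{24}$.
\end{remark}

\section{Asymptotics of the Betti form}\label{asymp}

We now prove Proposition~\ref{estimate}. The only asymptotic Hodge theory that we use is the one-variable theory of \cite{Schmid}. Uniformity in several variables comes from a bound on the mass of $\omega$ on algebraic curves.

\subsection{Estimates in one variable}

\begin{lemma}\label{mean}
There is a constant $c$, depending only on the Hodge numbers, with the following property. For any normal function on the unit disc, with coordinate $x+iy$, and any flat section $w$ of $\W$,
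\[\|\nabla_x\sigma(0)\|^2\leq c\,\sup\|\sigma-w\|^2\qquad\text{and}\qquad\|\nabla_x\sigma(0)\|^2\leq c\int\omega.\]
\end{lemma}

\begin{proof}
Period maps decrease distances \cite[Section 3]{Schmid}. So on a disc $\Delta'$ whose radius depends only on the Hodge numbers, the Hodge norms are within a factor of two of the norm at $0$, and $F^0$ is the graph of a holomorphic family of maps $P:F^0(0)\to\overline{F^0(0)}$ with $P(0)=0$ and $\|P\|\leq\frac12$. Write $\sigma-w=v+\bar v$ with $v\in\overline{F^0(0)}$. The class of $\sigma-w$ modulo $F^0$ is holomorphic, which means that $h=v-P\bar v$ is holomorphic. By Cauchy's estimates for $h$ and $P$,
\[\|\nabla_x\sigma(0)\|^2\leq c'\int_{\Delta'}\|\sigma-w\|^2\,dx\,dy.\]
This gives the first inequality. For the second, take $w$ to be the mean of $\sigma$ over $\Delta'$ and apply the Poincar\'e inequality.
\end{proof}

For a $1$-form $\alpha$ defined off $D$ and an arc $\gamma$, write $\res_\gamma\alpha$ for the limit of $\int_{|t|=\epsilon}\gamma^*\alpha$ as $\epsilon\to0$.

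\begin{lemma}\label{primitive}
On the complement of $D$ in a polydisc, $\omega$ has a primitive $\alpha$ such that $\res_\gamma\alpha=\mu(m)$ for every arc $\gamma$ with contact vector $m$.
\end{lemma}

\begin{proof}
Let $x_j=\operatorname{Re}z_j$, and write $\sigma=\exp(\sum x_jN_j)\,w$, so that $w$ is single-valued. The function $Q(N_iw,N_jw)$ is constant on $W$ because $N_i$ and $N_j$ commute, and it vanishes at $w_i$. Therefore, for a fixed $w_*\in W$, the form
\[\widetilde\alpha=\tfrac12Q(w-w_*,dw)+\sum_jq_j(w)\,dx_j\]
on $(\R/\Z)^p\times W$ satisfies $d\widetilde\alpha=\frac12Q(d\sigma,d\sigma)$. Let $\alpha$ be its pullback.

Restrict to the arc, with coordinate $t=e^{2\pi iz}$ and $N=N_m$. We claim that $\|\sigma-w_m\|$ is bounded. By admissibility, $F^0\E$ has a section $e^{zN}(w_m+f(t))$ with $f$ holomorphic at $0$ and $V_\C$-valued. Transversality gives $Nf(0)\in F^{-1}_{\lim}V$. Since $N$ is strict for the limit Hodge filtration, $f(0)\in\ker N+F^0_{\lim}V$. After subtracting a section of $F^0\V$, we may assume that $Nf(0)=0$. Invariant flat sections have bounded norm, and the frame of Deligne's extension grows at most like a power of $|\log|t||$; see \cite[Section 6]{Schmid}. Hence $e^{zN}f(t)$ is bounded. The real vector $\sigma-w_m$ is congruent to it modulo $F^0$, which proves the claim.

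Lemma~\ref{mean}, applied to discs of radius $\frac12\operatorname{Im}z$, now gives $\|\nabla_x\sigma\|=O(1/\operatorname{Im}z)$. So $Q(\sigma-w_m,d\sigma)$ has residue zero. The form $\widetilde\alpha-\frac12Q(\sigma-w_m,d\sigma)$ is closed on the total space of $\gamma^*\W$, and it follows that $\res_\gamma\alpha$ is the period of $\widetilde\alpha$ along the flat section $\sigma=w_m$. The pullback of $\widetilde\alpha$ by $x\mapsto(x,e^{-\sum x_jN_j}w_m)$ is closed on $\R^p/\Z m$, so we may compute this period on the segment from $0$ to $m$. There $w=w_m$, and the period is $\mu(m)$.
\end{proof}

\subsection{The mass on algebraic curves}

\begin{lemma}\label{mass}
As $X\subset S$ ranges over irreducible curves of bounded degree that are not contained in $D$, the integrals $\int_{X\cap U}\omega$ are bounded.
\end{lemma}

\begin{proof}
Let $j:U\to S$ be the inclusion, let $\mathcal A^i$ be the sheaf of smooth $i$-forms, and define $\mathcal Q$ by the exact sequence
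\[0\to\R_S\to j_*\mathcal A^0_U\to j_*\mathcal A^1_U\to\mathcal Q\to0.\]
Two primitives as in Lemma~\ref{primitive} differ by a closed form with no periods around the branches of $D$. Hence these primitives define a global section of $\mathcal Q$. The two middle sheaves are fine, so $\Gamma(\mathcal Q)/\mathcal A^1(U)=H^2(S,\R)$. Comparing with the de Rham resolution on $S$, we find a closed $2$-form $\beta$ on $S$ and a $1$-form $\tau$ on $U$ such that, locally on $S$, $\alpha-\tau$ is a smooth primitive of $\beta$ plus an exact form. Thus $\omega=\beta+d\tau$ and $\res_\gamma\tau=\mu(m)$. By Stokes' theorem on the normalization of $X$,
\[\int_{X\cap U}\omega=\int_X\beta-\sum_s\mu(m_s),\]
where $s$ runs over the branches of $X$ at points of $D$. The first term is bounded. Since $\sum|m_s|=X\cdot D$ is bounded, the second takes finitely many values.
\end{proof}

\subsection{Proof of Proposition~\ref{estimate}}

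Near a given point $s\in S$, choose coordinates $t_1,\ldots,t_n$ that are rational functions on $S$, with $D=\{t_1\cdots t_p=0\}$. After rescaling them and translating the last $n-p$ slightly, we may assume that the chart contains the closed unit polydisc and that $0<|t_j(s)|<e^{-4\pi}$ for $j>p$. We then treat all $n$ coordinate hyperplanes as boundary, with $N_j=0$ for $j>p$. This does not affect (4), because $\ell_{p+1},\ldots,\ell_n$ are bounded near $s$.

A \emph{coordinate disc} is obtained by fixing all coordinates but one at nonzero values. These discs lie on curves of bounded degree. By Lemma~\ref{mass}, $\omega$ has mass at most some constant $M$ on each of them. By Fubini's theorem $\omega$ has finite mass, and (1) follows from the Skoda--El Mir theorem \cite[III.2]{Demailly}.

Let $\phi$ be a potential, with $\phi\leq0$ on the unit polydisc. The form $d^c\phi-\alpha$ is closed. If $c_j$ is its period around $t_j=0$, then $dd^c(\phi\circ\gamma)$ has mass $\mu(m)+\sum c_jm_j$ at the origin. In particular, it has mass $c_j$ at the center of each coordinate disc in the $j$th direction. As $\overline\omega$ puts no mass on $\{t_j=0\}$, Fubini's theorem forces $c_j=0$. This proves (2).

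For $\ell\in\R^n_{\geq0}$, let $\overline\phi(\ell)$ be the mean of $\phi$ on the torus $|t_j|^2=e^{-\ell_j}$. It is convex. Its partial derivatives are, up to sign, means of masses of $\omega$ on coordinate discs, so they lie in $[-M,0]$. Hence $\overline\phi(R\ell)/R$ converges as $R\to\infty$, uniformly on $|\ell|=1$, to a convex Lipschitz function. For integral $m$, apply (2) to the arcs $t_j=u_jt^{m_j}$ with $|u_j|=1$, and average over $u$. By monotone convergence, the slope of $R\mapsto\overline\phi(Rm)$ tends to $-\mu(m)$. This proves (3), and shows that
\begin{equation}\label{average}
\overline\phi(\ell)=-\mu(\ell)+o(|\ell|).
\end{equation}

On each of these arcs, $\phi-\mu(m)\log|t|^2$ is subharmonic, and it is nonpositive on $|t|=1$. So $\phi\leq-\mu(\ell)$ on the arcs, and hence everywhere on the punctured unit polydisc by continuity. The function $h=-\mu(\ell)-\phi$ is therefore nonnegative, and its torus means are $o(|\ell|)$ by \eqref{average}.

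It remains to bound $h$ pointwise. By the second inequality of Lemma~\ref{mean}, applied to discs of radius $\frac12$ in the coordinate $z_j$, the Laplacian of $\phi$ in the coordinates $z$ is bounded on the region where all $\operatorname{Im}z_j\geq1$. Let $\mathcal B$ be the ball of radius $\frac12$ about a point $z$ with all $\operatorname{Im}z_j\geq2$. Then $\phi(z)$ differs from the mean of $\phi$ on $\mathcal B$ by $O(1)$. The same holds for the Lipschitz function $\mu(\ell)$, and hence for $h$. Since $h\geq0$, its mean on $\mathcal B$ is at most a constant times its largest mean on a torus meeting $\mathcal B$. Thus $0\leq h\leq o(|\ell|)+O(1)$, which is (4). \qed

\section{Comparison with the powers of the Betti form}\label{CW}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemmas~\ref{product} and \ref{functorial}, we may blow up strata until every intersection of components of $D$ is connected. Then $\Sigma$ is a union of faces of an orthant $\R^a_{\geq0}$, where $D_1,\ldots,D_a$ are the components. Choose metrics on the bundles $\mathcal O(D_j)$ so that the functions $\ell_j=-\log\|1_{D_j}\|^2$ are positive, and put $G=\sum\ell_j$. Fix a K\"ahler form $\vartheta$, and write $\overline\omega=\beta+dd^c\varphi$ with $\beta$ a smooth $(1,1)$-form.

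We first approximate $\omega$. Let $X_i$ be the set of $x\in\frac1i\Z^a\cap[0,M]^a$ with $x\cdot\ell\geq\mu(\ell)$ on $\Sigma$. A point of $[0,M]^J$ that satisfies this inequality on one cone $\R^J_{\geq0}$ satisfies it on all of $\Sigma$ once its remaining coordinates are set equal to $M$. Hence $\min_{x\in X_i}x\cdot\ell=\mu^{(i)}(\ell)$ on $\Sigma$. On $U$, define
\[\varphi_i=\frac1i\log\sum_{x\in X_i}\exp(-i\,x\cdot\ell),\qquad\omega_i=\beta+dd^c\varphi_i,\]
for positive integers $i$. The sets $X_i$ are uniformly bounded and the forms $dd^c\ell_j$ extend smoothly to $S$, so $dd^c\varphi_i\geq-c\vartheta$ with $c$ independent of $i$. By Proposition~\ref{estimate}(4),
\begin{equation}\label{close}
|\varphi-\varphi_i|\leq\frac2i\,G+O_i(1).
\end{equation}
On a modification $b:\widetilde S\to S$ on whose cones $\mu^{(i)}$ is linear, $\omega_i$ extends to a smooth form of class $b^*\eta-\Phi(\mu^{(i)})$. By Lemma~\ref{brion} and \eqref{box},
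\[\lim_{i\to\infty}\int_U\omega_i^d\wedge\xi=\int_S\langle\D_\nu^d\rangle\cup[\xi].\]
So it suffices to prove that $\int_U(\omega^d-\omega_i^d)\wedge\xi=O(1/i)$.

Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $h$ be a smooth convex function with $h''\geq1$ on $[1,2]$ that is constant on $[3,\infty)$. Put $\chi_R=\chi(G/R)$ and
\[\Upsilon=c'\vartheta+dd^c\big(\varphi+\varphi_i+R\,h(G/R)\big).\]
We have
\[dd^c\big(R\,h(G/R)\big)=h'\,dd^cG+\frac{h''}R\,dG\wedge d^cG,\qquad R\,dd^c\chi_R=\chi'\,dd^cG+\frac{\chi''}R\,dG\wedge d^cG.\]
For a large constant $c'$, independent of $i$ and $R$, it follows that $\Upsilon\geq\vartheta$ on $U$, and that $\omega$, $\omega_i$, $R\,dd^c\chi_R$ and $\xi$ are uniformly bounded in the metric $\Upsilon$. Moreover,
\[\int_U\Upsilon^n\leq\int_S(c'\vartheta)^n.\]
Indeed, truncating the potential of $\Upsilon$ from below leaves it unchanged near any given compact subset of $U$ and produces a bounded $c'\vartheta$-plurisubharmonic function, whose total Monge--Amp\`ere mass is the right-hand side \cite[III.3]{Demailly}. In particular, $\omega^d\wedge\xi$ is integrable.

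Since $\chi_R$ has compact support in $U$, we can integrate by parts:
\[\int_U\chi_R\,(\omega^d-\omega_i^d)\wedge\xi=\int_U(\varphi-\varphi_i)\,dd^c\chi_R\wedge\sum_{j=0}^{d-1}\omega^j\wedge\omega_i^{d-1-j}\wedge\xi.\]
The right-hand side is at most a constant times $R^{-1}\sup_{G\leq2R}|\varphi-\varphi_i|$ in absolute value. Letting $R\to\infty$ and using \eqref{close} gives the required bound $O(1/i)$.

If $d>\rk\nu$, then $\omega^d=0$, so the $(d,d)$-class $[\Om_\nu]_d$ vanishes by Poincar\'e duality. If $d\leq\rk\nu$, it pairs positively with $\vartheta^{n-d}$.
\end{proof}

\section{The relations in the Chow ring}\label{chow}

In this section, all variations are integral. A polarized variation of type $\{(-1,0),(0,-1)\}$ is the first homology of an abelian scheme, and its admissible normal functions are the algebraic sections of that scheme \cite{Deligne,Andre,Saito}.

\subsection{Abelian schemes}

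\begin{proposition}\label{abelian}
Let $\nu$ be a section of a polarized abelian scheme $\mathcal X\to U$ of relative dimension $g$, and let $\Pi$ be any product of conical divisors on $S$. Then $\langle\D_\nu^d\,\Pi\rangle=0$ for all $d>g$.
\end{proposition}

\begin{proof}
Compactify $\mathcal X$ to a pair $\overline{\mathcal X}$ with a morphism $\pi:\overline{\mathcal X}\to S$. Let $x$ be the tautological section of $\mathcal X\times_U\mathcal X\to\mathcal X$. For $r\geq1$ and any section $\nu'$ of $\mathcal X\to U$, the map $x\mapsto rx-\nu'$ is a self-map of $\mathcal X$ over $U$, of degree $r^{2g}$. It becomes an alteration over $S$ after the source is blown up. Lemmas~\ref{product}(1) and \ref{functorial} give
\[\pi_*\langle\D_{rx-\nu'}^j\,\pi^*\Pi\rangle=r^{2g}\,\pi_*\langle\D_x^j\,\pi^*\Pi\rangle.\]
For $\nu'=0$ we have $\D_{rx}=r^2\D_x$, so both sides vanish unless $j=g$. Together with Lemma~\ref{product}(2), this shows that
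\begin{equation}\label{push}
\pi_*\langle\D_{rx-\nu}^j\,\pi^*\Pi\rangle=\begin{cases}\delta\,r^{2g}\langle\Pi\rangle&\text{if }j=g,\\0&\text{otherwise,}\end{cases}
\end{equation}
where $\delta>0$ is the top self-intersection number of the polarization. This holds for every $\Pi$.

Now complete the square. Since $\D_\nu$ is quadratic in $\nu$,
\[r\big((r-1)\D_x+\D_{x-\nu}\big)=\D_{rx-\nu}+(r-1)\,\pi^*\D_\nu.\]
Raise both sides to the power $g+d$, multiply by $\pi^*\Pi$, and push forward. By \eqref{push},
\[\pi_*\Big\langle\big((r-1)\D_x+\D_{x-\nu}\big)^{g+d}\,\pi^*\Pi\Big\rangle=\delta\binom{g+d}{d}\,r^{g-d}(r-1)^d\,\langle\D_\nu^d\,\Pi\rangle\]
for all positive integers $r$. The left-hand side is a polynomial in $r$. If $d>g$, the right-hand side has a pole at $r=0$ unless $\langle\D_\nu^d\,\Pi\rangle=0$.
\end{proof}

\subsection{Reduction to abelian schemes}

We use three facts about an admissible graded-polarized variation of integral mixed Hodge structure on a smooth irreducible variety $X$. Let $G$ be the identity component of the Zariski closure of its monodromy group.
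\begin{enumerate}
\item[\textbf{(H1)}] At a Hodge generic point, $G$ is a normal subgroup of the Mumford--Tate group. If the monodromy is trivial, then the variation is constant \cite{Andre}.
\item[\textbf{(H2)}] The lifted period map takes values in a single $G(\C)$-orbit $\check{\mathcal D}$ of filtrations. If $\Lambda\subset X$ is an irreducible analytic germ that is Zariski dense in $X$, then the graph of the period map over $\Lambda$ has Zariski closure of dimension at least $\dim\Lambda+\dim\check{\mathcal D}$ in $X\times\check{\mathcal D}$. This is the Ax--Schanuel theorem \cite{Chiu,GK}.
\item[\textbf{(H3)}] The period map to an arithmetic quotient of the period domain is a dominant algebraic morphism followed by a closed immersion \cite{BBT}.
\end{enumerate}

\begin{lemma}\label{split}
After an alteration of $(S,D)$, one has
\[\D_\nu=\D_{\nu'}+f^*\D_{\nu''},\]
where $\nu'$ is a section of a polarized abelian scheme of relative dimension $g'$, the map $f:S\to Y$ is a morphism of pairs, $\nu''$ is an admissible normal function on the interior of $Y$, and $g'+\dim Y\leq\rk\nu$.
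\end{lemma}

\begin{proof}
Alterations do not change $\rho:=\rk\nu$. Pass to a finite cover on which the monodromy group of $\E$ is neat, so that all of its subgroups have connected Zariski closure. On the open set where $\omega$ has rank $\rho$, the level sets of $\sigma$ in a flat trivialization have tangent space $\ker\omega$. They are therefore complex submanifolds of dimension $n-\rho$.

Call a point of this open set \emph{general} if it is Hodge generic for $\E$, and if the period map of each rational subquotient of $\E$ has maximal rank there. This excludes countably many proper analytic subsets. Let $\Lambda$ be a small connected piece of the level set through a general point, and let $X$ be the smooth locus of its Zariski closure in $U$. The set $\Lambda\cap X$ still contains a general point $s$, and we shrink $\Lambda$ around $s$.

Let $G\subset\operatorname{GL}(\E_{\Q,s})$ be the Zariski closure of the monodromy group of $X$. The elements of $G$ acting trivially on $\V_s$ are the translations of $\W_s$ by a rational subspace $V'\subset\V_s$. The quotient $G/V'$ is reductive, by Deligne's semisimplicity theorem \cite{Deligne}. Hence
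\[E'':=(\E_{\Q,s}/V')^G\]
surjects onto $\Q(0)$. The point $s$ is Hodge generic both in $U$ and in $X$. By (H1), the Mumford--Tate group at $s$ normalizes $G$ and contains the monodromy group of $U$. It therefore preserves $V'$ and $E''$, and these spaces extend to subvariations $\V'\subset\V_\Q$ and $\E''\subset\E_\Q/\V'$ on all of $U$. Let $\nu'$ be the orthogonal projection of $\nu$ to $\V'$. The projection of $\nu$ to $(\V')^\perp$ is induced by the normal function $\nu''$ that $\E''$ defines, so $\D_\nu=\D_{\nu'}+\D_{\nu''}$.

By (H1), $\E''$ is constant on $X$. This has two consequences. First, its period map has rank at most $n-\dim X$ at $s$, and hence everywhere. Second, the restriction of $\nabla\sigma$ to $X$ takes values in $\V'$. By \eqref{type}, the space $T_sX/T_s\Lambda$ injects into $(V')^{-1,0}$, so
\begin{equation}\label{upper}
\dim X-\dim\Lambda\leq h^{-1,0}(V')\leq\tfrac12\dim V'=:g'.
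\end{equation}

On the other hand, the period map sends $\Lambda$ into the subvariety $\mathcal H\subset\check{\mathcal D}$ of filtrations with $\sigma(s)\in F^0$. Translation by $v\in V'_\C$ fixes a filtration exactly when $v\in F^0$. Since $V'$ is normal in $G$, all of its orbits in $\check{\mathcal D}$ have dimension $g'$, and each of them meets $\mathcal H$ at most once. Thus $\dim\mathcal H\leq\dim\check{\mathcal D}-g'$. The graph in (H2) lies in $X\times\mathcal H$, and so $\dim X-\dim\Lambda\geq g'$.

It follows that both inequalities in \eqref{upper} are equalities. Hence $\V'$ has type $\{(-1,0),(0,-1)\}$, and the period map of $\E''$ has rank at most $n-\dim X=\rho-g'$. After rescaling the lattice of $\V'$, we may regard $\nu'$ as a section of an abelian scheme with a rational polarization.

Finally, pass to a finite cover on which the monodromy of $\E''$ lies in a neat arithmetic group. By (H3), $\E''$ is pulled back along a dominant morphism to a variety $Y^\circ$ of dimension at most $\rho-g'$. After a generically finite base change and shrinking, $Y^\circ$ is smooth and this morphism has a section. The variation on $Y^\circ$ is then admissible, being a pullback of $\E''$, and its local monodromy is unipotent by neatness. It remains only to compactify $Y^\circ$ and resolve the resulting rational map from $S$.
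\end{proof}

\subsection{Proof of Theorem~\ref{main}}

If $d\leq\rk\nu$, then $[\Om_\nu]_d$ is already nonzero in cohomology, by Theorem~\ref{main2}. Suppose that $d>\rk\nu$. By Lemmas~\ref{product}(1) and \ref{functorial}, we may make the alteration of Lemma~\ref{split}. Then
\[d!\,[\Om_\nu]_d=\sum_{j=0}^d\binom dj\big\langle\D_{\nu'}^j\,f^*\D_{\nu''}^{d-j}\big\rangle.\]
The terms with $j>g'$ vanish by Proposition~\ref{abelian}. In the other terms $d-j>\dim Y$, so they vanish by Lemma~\ref{product}(3). \qed

\subsection{Relations with real multiplication}

Let $\nu$ be a section of a polarized abelian scheme $\mathcal X\to U$, and let $\mathcal S\subset\operatorname{End}(\mathcal X/U)\otimes\R$ be the space of Rosati-symmetric elements. A rational positive definite $\theta\in\mathcal S$ gives a polarization $Q(\theta\,\cdot,\cdot)$, and hence a conical divisor $\D_{\nu,\theta}=(\eta_\theta,\mu_\theta)$. Both components are additive in $\theta$, so they extend linearly to $\mathcal S$. If $\theta$ is positive semidefinite, then $\mu_\theta$ is Lipschitz and a limit of concave functions, so $\D_{\nu,\theta}$ is again a conical divisor.

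\begin{theorem}\label{real}
If $\theta\in\mathcal S$ is positive semidefinite, of rank $\rho$ on the Lie algebra of a fiber, then $\langle\D_{\nu,\theta}^d\rangle=0$ in $A^d(S)$ for all $d>\rho$.
\end{theorem}

\begin{proof}
By Lemma~\ref{product} and continuity, $\langle\D_{\nu,\theta}^d\rangle=P(\theta)$ for a homogeneous polynomial $P$ of degree $d$ on $\mathcal S$. Let $a\in\mathcal S$ be an endomorphism of $\mathcal X$ with all eigenvalues greater than $1$. Completing the square now gives
\[\D_{x,a-1}+\D_{x-\nu,1}=\D_{ax-\nu,a^{-1}}+\pi^*\D_{\nu,1-a^{-1}}.\]
The map $x\mapsto ax-\nu$ has degree $\det(a)^2$, where the determinant is taken on the Lie algebra, and the polarization attached to $a^{-1}$ has top self-intersection number $\delta/\det(a)$. As in Proposition~\ref{abelian}, we conclude that $\det(a)P(1-a^{-1})$ agrees with a polynomial in $a$. These $a$ are Zariski dense, so the agreement holds for all invertible $a\in\mathcal S$.

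Take $a=(1+t\theta)^{-1}$, which remains bounded as $t\to+\infty$. Then $(-t)^dP(\theta)/\det(1+t\theta)$ is bounded. The denominator has degree $\rho$ in $t$, so $P(\theta)=0$ when $d>\rho$.
\end{proof}

If $\mathcal S$ contains a totally real field $F$ of rational endomorphisms, then each minimal idempotent of $F\otimes\R$ has rank $g/[F:\Q]$.

\section{Connection to Pixton's formula}\label{curves}

\subsection{The two classes on the moduli space of curves}

The cones of $\M_{g,n}$ correspond to stable graphs $\Gamma$, with one coordinate $\ell_e$ for each edge. Orient the edges, and let $\partial$ be the boundary map from $\R^{E(\Gamma)}$ to $\R^{V(\Gamma)}$. Let $b$ be the multidegree of $L=\omega_{\log}^{\otimes k}(-\sum a_i[x_i])$. A \emph{flow} is a real solution of $\partial w=b$. Put
\[\eta_L=-\frac{k^2}2\kappa_1+\frac12\sum_ia_i^2\psi_i,\qquad\mu_L(\ell)=\min_{\partial w=b}\frac12\sum_e\ell_ew_e^2.\]
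The Newton region of $\mu_L$ consists of those $x$ for which some flow satisfies $\frac12w_e^2\leq x_e$ for all $e$. Removing directed cycles from a flow decreases the $|w_e|$ until they are bounded by $|b|$, so $\mu_L$ is conical. We write $I_\Gamma(b)$ for $I_{\mu_L}$ on the cone of $\Gamma$, and set
\[\Om_{g,A,k}=e^{\eta_L}\,\Phi(I_\Gamma(b)).\]

The biextension bundle of $\nu_{A,k}$ is the inverse of the Deligne pairing of $L$ with itself, which extends to $\M_{g,n}$ with class $2\eta_L$. Along an arc with contact vector $m$, a local generator $s$ of this extension satisfies $-\log\|s\|^2=2\mu_L(m)\log|t|^2+O(1)$; see \cite{HdJ} and \cite{Hain}. In other words, on any alteration of $\M_{g,n}$ by a projective pair, the pullback of $(\eta_L,\mu_L)$ is the conical divisor of $\nu_{A,k}$. Theorem~\ref{main} and Lemma~\ref{product}(1) therefore give
\begin{equation}\label{purevanishing}
[\Om_{g,A,k}]_d=0\qquad\text{for }d>g.
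\end{equation}

Pixton's graph sum can be written in the same way \cite[Section 6]{HMPPS}, since $\ell_e$ corresponds to minus the sum of the two $\psi$ classes at the node. Namely, $\Omega_{g,A,k}=e^{\eta_L}\Phi(P_\Gamma(b))$, where
\[P_\Gamma(b)=\bigg(r^{-h_1(\Gamma)}\sum_{\substack{w\in\{0,\ldots,r-1\}^{E(\Gamma)}\\\partial w\equiv b\bmod r}}\ \prod_ee^{\frac12\ell_ew_e(r-w_e)}\bigg)\bigg|_{r=0}.\]
The sum of any polynomial over these $w$ is, for large $r$, a polynomial in $r$ divisible by $r^{h_1(\Gamma)}$; see \cite[Appendix A]{JPPZ} and \cite[Lemma 2.2]{CJ}. This defines the value at $r=0$, and it also allows us to replace $w_e(r-w_e)$ by $-w_e^2$.

\subsection{Sums over spanning trees}

For a spanning tree $T$, let $w_T(b)$ be the unique flow supported on $T$. For an edge $f\notin T$, let $\gamma_{f,T}=f-w_T(\partial f)$ be its fundamental circuit. Introduce a variable $z_e$ for each edge, and put $z_{f,T}=\gamma_{f,T}\cdot z$. Let $\mathcal G:\C[[z]]\to\C[[\ell]]$ be the continuous linear map with
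\[\mathcal G(e^{w\cdot z})=e^{-\frac12\sum\ell_ew_e^2}\quad\text{for all }w.\]

\begin{lemma}\label{trees}
The function
\[H_\Gamma(b;z)=\sum_Te^{w_T(b)\cdot z}\prod_{f\notin T}\frac{z_f}{z_{f,T}}\]
is entire in $(b,z)$, and $I_\Gamma(b)=\mathcal G(H_\Gamma(b;z))$.
\end{lemma}

\begin{proof}
The only possible poles are simple ones, along $\gamma\cdot z=0$ for a circuit $\gamma$. Group the singular terms according to the subgraph $T\cup\{f\}$ containing $\gamma$. Within one group, $f$ runs over the edges of $\gamma$ and the singular factor is $\gamma_fz_f/(\gamma\cdot z)$. The remaining factors agree on $\gamma\cdot z=0$. Since $\sum_f\gamma_fz_f=\gamma\cdot z$, the pole cancels. So $H_\Gamma$ is entire, and it has exponential type in $z$.

For $c\in\R_{>0}^{E(\Gamma)}$, let $K_c$ be the polytope of flows with $|w_e|\leq c_e$. For $\ell_e>0$, substituting $x_e=\frac12c_e^2$ gives
\[I_\Gamma(b)=\int_{\{c\,\mid\,K_c\neq\emptyset\}}\ \prod_e\ell_ec_e\,e^{-\frac12\ell_ec_e^2}\,dc.\]
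Choose a real vector $y$ that pairs nontrivially with every circuit, and let $\epsilon_{f,T}$ be the sign of $y\cdot\gamma_{f,T}$. For almost all $c$, the polytope $K_c$ is empty or simple. In the latter case there is exactly one $T$ for which
\[w=w_T(b)+\sum_{f\notin T}\epsilon_{f,T}\,c_f\,\gamma_{f,T}\]
lies in $K_c$, because such a point is the vertex at which $y$ is maximal. The condition for this is $c_e\geq|w_e|$ for all $e\in T$. Integrating over these $c_e$, we find
\[I_\Gamma(b)=\sum_T\int_{c_f>0}\ \prod_{f\notin T}\Big(-\epsilon_{f,T}\frac{\partial}{\partial w_f}\Big)\,e^{-\frac12\sum\ell_ew_e^2}\ \prod_{f\notin T}dc_f.\]
Now write the Gaussian as $\int_{\operatorname{Re}z=-y}e^{w\cdot z}\,d\varpi$, where $d\varpi=\prod_ee^{z_e^2/2\ell_e}\,dz_e/(i\sqrt{2\pi\ell_e})$. The integral over $c_f$ converges absolutely on this contour and gives $z_f/z_{f,T}$. Hence $I_\Gamma(b)=\int H_\Gamma\,d\varpi$. Since $H_\Gamma$ has exponential type, its Taylor series can be integrated term by term, and the result is $\mathcal G(H_\Gamma)$.
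\end{proof}

The corresponding formula for Pixton's class is Zagier's \cite{Pixton}. We include a proof.

\begin{lemma}[Zagier]\label{zagier}
One has
\[P_\Gamma(b)=\mathcal G\Big(\sum_Te^{w_T(b)\cdot z}\prod_{f\notin T}\frac{z_f}{e^{z_{f,T}}-1}\Big).\]
\end{lemma}

\begin{proof}
Put $x_e=e^{z_e}$. Over the field $\C(x)$, consider the group algebra of the lattice of $c\in\Z^{V(\Gamma)}$ with sum zero. Denote its basis by $y^c$, and put $y_e=y^{\partial e}$. At any point of the corresponding torus, the edges with $x_ey_e=1$ contain no circuit, so they lie in a spanning tree. By the Nullstellensatz,
\[1=\sum_TR_T\prod_{f\notin T}(1-x_fy_f),\qquad R_T=\sum_cR_{T,c}\,y^c.\]
Evaluating at $y^c=e^{-w_T(c)\cdot z}$ gives $\sum_cR_{T,c}\,e^{-w_T(c)\cdot z}=\prod_{f\notin T}(1-e^{z_{f,T}})^{-1}$.

Reduce the lattice modulo $r$. The sum of $e^{w\cdot z}$ over Pixton's weightings is the coefficient of $y^b$ in $\prod_e\sum_{j=0}^{r-1}(x_ey_e)^j$. Multiplying by the above expression for $1$, we see that for large $r$ it equals
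\[\sum_T\prod_{f\notin T}(1-e^{rz_f})\sum_cR_{T,c}\,e^{(w_T(b-c)+r\epsilon_{T,c})\cdot z},\]
where $\epsilon_{T,c}\in\{0,1\}^T$ marks the negative entries of $w_T(b-c)$. After clearing the denominators of the $R_{T,c}$, this is an identity between power series in $z$ with coefficients polynomial in $r$. Divide by $r^{h_1(\Gamma)}$, set $r=0$, and apply $\mathcal G$.
\end{proof}

\subsection{Proof of Theorem~\ref{main3}}

The entire function $H_\Gamma$ is invariant under $(b,z)\mapsto(tb,z/t)$. By Lemma~\ref{trees}, the part of $I_\Gamma(b)$ of degree $d$ in $\ell$ is therefore a homogeneous polynomial of degree $2d$ in $b$. This proves the first assertion.

Let $\beta(u)=\frac1{e^u-1}-\frac1u$, a power series in $u$. In Lemma~\ref{zagier}, write each factor as $z_f/z_{f,T}+z_f\beta(z_{f,T})$ and expand the product. Let $J$ be the set of edges at which the second summand is chosen. Then $\Gamma\setminus J$ is connected, and $T$ runs over its spanning trees. For $u\in\R^J$, we have
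\[w_T(b)\cdot z+\sum_{f\in J}u_fz_{f,T}=u\cdot z+w_T(b-\partial u)\cdot z.\]
Also, $\mathcal G(z_fe^{u_fz_f})=-\ell_fu_fe^{-\ell_fu_f^2/2}$, and $\beta(\partial_u)(-u^{i+1})|_{u=0}=-B_{i+2}/(i+2)=\zeta(-1-i)$. Combining these identities with Lemma~\ref{trees}, we obtain
\[P_\Gamma(b)=\sum_JZ\Big(\prod_{f\in J}\ell_f\,e^{-\frac12\ell_fu_f^2}\cdot I_{\Gamma\setminus J}(b-\partial u)\Big).\]
The orientations of the edges in $J$ do not matter, since $Z$ annihilates odd powers.

Now apply $e^{\eta_L}\Phi$. For the terms with $|J|=j$, the factor $\prod_{f\in J}\ell_f$ becomes the pushforward $\frac1{2^jj!}\iota_{j*}$. Each factor $e^{-\ell_fu_f^2/2}$ becomes the contribution to $e^{\eta_L}$ of two new markings with weights $\pm u_f$, and $b-\partial u$ is the multidegree for these weights. This is the formula in the theorem.

If $d>g$, the codimension-$d$ part of the $j$th term involves only the codimension-$(d-j)$ part of a class $\Om$ in genus $g-j$. By \eqref{purevanishing}, this part vanishes for all integers $u_1,\ldots,u_j$, and hence as a polynomial in $u$. Therefore $[\Omega_{g,A,k}]_d=0$. \qed

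\end{document}
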